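\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\XX}{\mathscr X}
\newcommand{\BB}{\mathscr B}
\newcommand{\UU}{\mathscr U}
\newcommand{\Leb}{\mathscr L^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\di}{\,\mathrm d}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\step}[2]{\par\smallskip\textit{Step~#1: #2}.}
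\allowdisplaybreaks

\begin{document}

\title[A $\log\log$ criterion for the Euler flow]{A $\log\log$ criterion for the uniqueness of the Euler flow\\ with merely integrable vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $2$-dimensional Euler equations have a unique global Lagrangian solution whenever the initial vorticity $\omega_0$ is integrable and its tail $m(\lambda)=\int_{\{|\omega_0|>\lambda\}}|\omega_0|$ satisfies $\int^{+\infty}\lambda^{-2}\log\log(1/m(\lambda))\di\lambda=+\infty$. This condition holds under Yudovich's hypothesis, but also on a residual subset of $L^1$. It allows vorticities lying in no $L^p_{\loc}$ with $p>1$ and velocities of locally infinite energy. A weighted version of it covers the localized Yudovich spaces of Crippa and Stefani, as well as vorticities that grow at infinity.

We work with general kernels obeying the size and oscillation bounds of the Biot--Savart kernel, and we construct Lagrangian solutions for all such kernels and all $L^1$ data. In this class of kernels the condition is exact: it holds if and only if every rearrangement of $\omega_0$ has a unique evolution. The proofs are elementary.
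\end{abstract}

\maketitle

\section{Introduction}

\subsection{Euler equations}
Let $\Omega\subset\R^2$ be a sufficiently regular open set, bounded or not (for the torus, see Remark~\ref{rem:torus}). We study the system
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t\omega+\div(v\omega)=0&\text{in }(0,+\infty)\times\Omega,\\
v=K\omega&\text{in }[0,+\infty)\times\Omega,\\
\omega|_{t=0}=\omega_0&\text{on }\Omega,
\end{cases}
\qquad
Kf(x)=\int_\Omega k(x,y)f(y)\di y.
\end{equation}
If $k$ is the Biot--Savart kernel, which on $\R^2$ is $k_{\rm BS}(x,y)=(x-y)^\perp/(2\pi|x-y|^2)$, these are the Euler equations for the vorticity $\omega$ and the velocity $v$ of an ideal fluid, see~\cite{MP94}. Following Crippa and Stefani~\cite{CS24}, we allow any \emph{admissible} kernel, by which we mean one satisfying Assumptions~\ref{ass:est} and~\ref{ass:div} below.

\subsection{Yudovich spaces}
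Yudovich proved well-posedness for bounded vorticities~\cite{Y63}, and later~\cite{Y95} for vorticities with $\|\omega_0\|_{L^p}\lesssim\Theta(p)$, where $\Theta\colon[1,+\infty)\to(0,+\infty)$ is non-decreasing and
\begin{equation}\label{eq:yud}
\int^{+\infty}\frac{\di p}{p\,\Theta(p)}=+\infty.
\end{equation}
Set $\|f\|_{L^p_{\ul}}=\sup_{x\in\Omega}\|f\|_{L^p(\Omega\cap B_1(x))}$, and let $Y^\Theta_{\ul}$ be the space of functions with $\|f\|_{L^p_{\ul}}\lesssim\Theta(p)$ for all $p\ge1$. Taniuchi~\cite{T04} extended the theory to $Y^\Theta_{\ul}(\R^2)$. For general kernels and domains the following is known. Throughout, we quote~\cite{CS24} by the numbering of its arXiv version.

\begin{theorem}[{Crippa--Stefani~\cite[Theorems~1.6 and~1.8]{CS24}}]\label{res:CS}
Let $k$ be admissible. If $\Theta$ satisfies~\eqref{eq:yud} and the associated modulus of continuity $r(1-\log r)\Theta(1-\log r)$ is concave, then each $\omega_0\in L^1\cap Y^\Theta_{\ul}$ generates exactly one Lagrangian weak solution with vorticity in $L^1\cap Y^\Theta_{\ul}$. If $\omega_0\in L^1\cap L^p_{\ul}$ with $p>2$, then a global weak solution exists.
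\end{theorem}

Other uniqueness criteria are based on Besov or mean oscillation norms, see~\cite{V99,BK14,DM23,IKKL26}. All these function spaces give the velocity an Osgood modulus of continuity. In a different spirit, Galeati~\cite{G26} obtains uniqueness for a residual set of initial velocities in $L^2$ by a weak--strong argument. For $k=k_{\rm BS}$, Lagrangian solutions with $L^1$ vorticity were constructed in~\cite{BC13,BBC16} by means of singular integrals.

Uniqueness does require some hypothesis. Choi~\cite{Ch26}, Coiculescu~\cite{Co26}, and Hou, Qin, Song and Zhang~\cite{HQSZa,HQSZb} have recently shown that it can fail for the Euler equations with $\omega_0\in\bigcap_{p<\infty}L^p$. In~\cite{HQSZb} it fails even with $\|\omega_0\|_{L^p}\lesssim p^{1+\eps}$.

\subsection{Tails and Lagrangian solutions}
Our aim is to show that, nevertheless, a uniqueness criterion need not involve any $L^p$ norm with $p>1$, nor any continuity of the velocity. Denoting by $f^*$ the decreasing rearrangement of $|f|$, we work in the space
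\[
\XX=\Big\{f\colon\Omega\to\R:\ \|f\|_\XX=\int_0^{+\infty}\frac{f^*(s)}{\sqrt{1+s}}\di s<+\infty\Big\}=L^1(\Omega)+L^{2,1}(\Omega).
\]
It contains $L^q(\Omega)$ for $1\le q<2$, and it equals $L^1(\Omega)$ if $|\Omega|<+\infty$. For $f\in\XX$ and $\lambda>0$, the \emph{tail} and the \emph{localized tail} of $f$ are
\[
m_f(\lambda)=\int_{\{|f|>\lambda\}}|f|\di x,
\qquad
\tau_f(\lambda)=\int_{\{|f|>\lambda\}}\frac{|f(x)|^2}{|f(x)|+|x|^2}\di x\le m_f(\lambda).
\]
Both are finite, non-increasing and right-continuous, and both vanish at infinity.

\begin{definition}[The $\log\log$ condition]
A function $\sigma\in\{m_f,\tau_f\}$ satisfies the \emph{$\log\log$ condition} if it is eventually zero or
\begin{equation}\label{eq:loglog}
\int^{+\infty}\log\log\Big(\frac1{\sigma(\lambda)}\Big)\frac{\di\lambda}{\lambda^2}=+\infty.
\end{equation}
We let $\UU$ be the set of $f\in\XX$ such that $\tau_f$ satisfies this condition. In particular, $f\in\UU$ whenever $m_f$ satisfies it.
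\end{definition}

We write $\Leb_E$ for the Lebesgue measure restricted to $E$, and $X_t=X(t,\cdot)$. A map $Y\colon\Omega\to\R^2$ has \emph{compression} $L\ge1$ if $Y_\#\Leb_\Omega\le L\Leb_\Omega$.

\begin{definition}[Lagrangian solution]\label{def:lag}
A triple $(\omega,v,X)$, with $X\colon[0,+\infty)\times\Omega\to\R^2$ Borel, is a \emph{Lagrangian solution} of~\eqref{eq:euler} starting from $\omega_0\in\XX$ if:
\begin{enumerate}[(i)]
\item for each $T>0$ there is $L$ such that $X_t$ has compression $L$ for all $t\le T$;
\item $\omega_t=(X_t)_\#\omega_0$ and $v_t=K\omega_t$ for all $t\ge0$;
\item for a.e.\ $x\in\Omega$, $X_t(x)=x+\int_0^tv_s(X_s(x))\di s$ for all $t\ge0$.
\end{enumerate}
\end{definition}

The Lagrangian solutions of Theorem~\ref{res:CS} are of this kind, see Section~\ref{sec:ex}. If $\omega_0\in L^1\cap L^{4/3}$, then $v_t\in L^4$ and a Lagrangian solution is also a distributional one. For rougher data, $v\omega$ need not be locally integrable.

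The corresponding Eulerian notion for divergence-free velocities goes back to~\cite{DL89}. We call $\omega\in L^\infty_{\loc}([0,+\infty);\XX)$ a \emph{renormalized solution} if, for every bounded $\beta\in C^1(\R)$ vanishing near $0$, the extension by zero of $\beta(\omega)$ solves $\partial_t\beta(\omega)+\div(\beta(\omega)K\omega)=0$ on $\R^2$ with datum $\beta(\omega_0)$.

\subsection{Main results}
We begin with uniqueness.

\begin{theorem}[Uniqueness]\label{res:uniq}
Let $k$ satisfy Assumption~\ref{ass:est} and let $\omega_0\in\UU$. Then at most one Lagrangian solution of~\eqref{eq:euler} starts from $\omega_0$. If $k$ is admissible and divergence-free, then every renormalized solution starting from $\omega_0$ coincides with the Lagrangian one.
\end{theorem}

Existence requires no condition on the tail.

\begin{theorem}[Existence]\label{res:ex}
Let $k$ be admissible. Then every $\omega_0\in L^1(\Omega)$ generates a Lagrangian solution of~\eqref{eq:euler}. If $k$ is divergence-free, so does every $\omega_0\in\XX$.
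\end{theorem}

Solutions also depend continuously on the datum at each point of $\UU$, see Remark~\ref{rem:stab}. The next statement describes the range of Theorem~\ref{res:uniq}.

\begin{corollary}\label{res:cor}
The uniqueness class $\UU$ has the following properties.
\begin{enumerate}[(i)]
\item It contains $\XX\cap Y^\Theta_{\ul}$ for every $\Theta$ satisfying~\eqref{eq:yud}.
\item It contains every $f\in\XX$ with $|f(x)|\le M(|x|)$, where $M$ is non-decreasing, $1\le M(R)\lesssim1+R$, and
\begin{equation}\label{eq:growth}
\int^{+\infty}\frac{\di R}{M(R)\,R\log R}=+\infty.
\end{equation}
\item It contains a dense $G_\delta$ subset of $L^1\cap L^p$, for each $p\in[1,+\infty)$.
\item Every $f\in\XX$ can be written as $f\one_E+f\one_{\Omega\setminus E}$ with both terms in $\UU$.
\end{enumerate}
\end{corollary}

By (i), we recover the uniqueness in Theorem~\ref{res:CS} without the concavity assumption, without $\omega_0\in L^1$, and without any $Y^\Theta_{\ul}$ bound at positive times. By (ii), the local bounds need not be uniform. By (iv), no proper linear subspace of $\XX$ contains $\UU$.

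For a concrete example, let $\omega_0=\sum_{j\ge1}a_j\one_{E_j}$, with $a_j\uparrow+\infty$ and $E_j$ disjoint. If the masses $\mu_j=a_j|E_j|$ satisfy $\mu_{j+1}\le2^{-j}\exp(-e^{a_j})$, then $\omega_0\in\UU$, see~\eqref{eq:limsup}. The height $a_j$ can be chosen after $\mu_j$. If $a_j=\exp(\mu_j^{-3})$ and the $E_j$ are discs in a bounded set, then $\omega_0$ lies neither in $H^{-1}_{\loc}$ nor in any $L^p_{\loc}$ with $p>1$.

Finally, \eqref{eq:loglog} and~\eqref{eq:growth} cannot be weakened in the class of admissible kernels. By a \emph{rearrangement} of $f$ we mean a function $g$ such that $g_\#\Leb=f_\#\Leb$ on $\R\setminus\{0\}$.

\begin{theorem}[Optimality]\label{res:opt}
Let $\Omega=\R^2$. There is a bounded, continuous, divergence-free admissible kernel $k_*$ with the following properties.
\begin{enumerate}[(i)]
\item For each $f\in\XX$ the following are equivalent:
\begin{enumerate}[(a)]
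\item $m_f$ satisfies the $\log\log$ condition;
\item for every admissible kernel, every rearrangement of $f$ generates at most one Lagrangian solution;
\item for the kernel $k_*$, every rearrangement of $f$ generates at most one Lagrangian solution.
\end{enumerate}
\item If (a) fails, there is a compactly supported $\omega_0$ with $m_{\omega_0}\le m_f$ which generates two Lagrangian solutions for the kernel $k_{\rm BS}+\eps k_*$, for every $\eps>0$.
\item If $M\ge1$ is non-decreasing and~\eqref{eq:growth} fails, there is $\omega_0\in C^\infty\cap\bigcap_{1\le p<\infty}L^p$ with $|\omega_0(x)|\le M(|x|)$ which generates two smooth Lagrangian solutions for the kernel $k_{\rm BS}+\eps k_*$, for every $\eps>0$.
\end{enumerate}
\end{theorem}

Theorems~\ref{res:uniq} and~\ref{res:ex} apply to the Euler equations themselves. By contrast, we do not prove (ii) and (iii) for $\eps=0$, so we make no claim that~\eqref{eq:loglog} is necessary for the unperturbed Biot--Savart law.

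\subsection{Strategy of the proof}
For uniqueness we estimate an averaged distance $D(t)$ between two flows, as in~\cite{MP94,CS24}. We do not look for a modulus of continuity of the whole velocity, and instead cut $\omega_0$ at a height $\lambda$. The lower part generates a log-Lipschitz field. The upper part generates a field which may be unbounded, but is small on average. This gives
\[
D'\lesssim\lambda\,D\log(1/D)+\tau_{\omega_0}(\lambda)^{1/3}\qquad\text{for all }\lambda\ge1.
\]
Choosing $\lambda$ in terms of $D$ leads to~\eqref{eq:loglog}. Distances are measured on the Riemann sphere, which is what discounts the distant vorticity.

For existence we need the stability of flows when $\omega$ is only integrable and $\nabla K$ is not a Calder\'on--Zygmund operator. Our argument descends from the logarithmic estimates of Crippa and De~Lellis~\cite{CD08}. It uses equi-integrability as in~\cite{BC13}, truncated potentials similar to those of Jabin~\cite{J10}, and an Osgood modulus in place of a linear one as in~\cite{LL15}.

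For optimality we build a chain of unstable blocks, each of which triggers the next. Cascades of this type, and the use of radial vortices with zero circulation, appear in~\cite{Ch26,HQSZb}. Here the choice of the kernel reduces the dynamics exactly to a system of ODEs.

\subsection{Organization of the paper}
Section~\ref{sec:ker} collects the estimates on $K$. Sections~\ref{sec:ex}, \ref{sec:un} and~\ref{sec:opt} deal with existence, uniqueness and optimality. The stability lemma for flows is in Appendix~\ref{sec:app}.

\section{Mapping properties of the kernel}\label{sec:ker}

\begin{assumption}[Size and oscillation]\label{ass:est}
The Borel kernel $k\colon\Omega\times\Omega\to\R^2$ satisfies, for all $x,y,z\in\Omega$ with $z\ne x,y$,
\begin{equation}\label{eq:ker}
|k(x,z)|\le\frac{C_1}{|x-z|},\qquad
|k(x,z)-k(y,z)|+|k(z,x)-k(z,y)|\le\frac{C_2\,|x-y|}{|x-z|\,|y-z|}.
\end{equation}
\end{assumption}

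In~\cite[Assumption~2.1]{CS24} the oscillation bound is written in the first variable only, but the uniqueness proof there uses it in both. Remark~\ref{rem:second} shows that both are needed.

Functions are extended by zero outside $\Omega$. We set $\Omega_R=\Omega\cap B_R$, $\jb x=(1+|x|^2)^{1/2}$ and
\[
r_j=2^{-2^j}\quad(j\ge1),\qquad \BB=\XX\cap L^\infty,\qquad \|f\|_\BB=\|f\|_\XX+\|f\|_{L^\infty}.
\]
We let $\ell(r)=r(1-\log r)$ on $[0,1]$ and $\ell(r)=1$ for $r>1$. This function is non-decreasing and concave. If $f\in\XX$, the sets $\{|f|>\lambda\}$ have finite measure, so dominated convergence gives
\begin{equation}\label{eq:trunc}
f\one_{\{|f|\le n\}\cap B_n}\to f\quad\text{in }\XX.
\end{equation}
For $r>0$ we consider the potentials
\[
If(x)=\int\frac{|f(z)|}{|x-z|}\di z,\qquad P_rf(x)=\int\frac{|f(z)|}{|x-z|\,(|x-z|+r)}\di z.
\]

\begin{lemma}[Potential estimates]\label{res:pot}
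If $Y$ has compression $L$, then $f\mapsto Y_\#f$ has norm at most $L$ on $\XX$ and on $\BB$. Moreover, for $h\ge0$ and $x\in\R^2$,
\begin{gather}
\|If\|_{L^\infty}+\|f\|_{L^2}\lesssim\|f\|_\BB,\qquad
\|If\|_{L^{3/2}(B_1(x))}\lesssim\|f\|_\XX,\label{eq:I}\\
\|P_rf\|_{L^\infty}\lesssim(1+\log^+\tfrac1r)\|f\|_\BB,\qquad
\|P_rf\|_{L^1(B_1(x))}\lesssim(1+\log^+\tfrac1r)\|f\|_\XX,\label{eq:P}\\
\int h\,If\di y\lesssim\|f\|_\XX\big(\|h\|_{L^1}+\|Ih\|_{L^\infty}\big).\label{eq:dual}
\end{gather}
\end{lemma}

\begin{proof}
The push-forward has norm at most $1$ on $L^1$ and at most $L$ on $L^\infty$. Hence it increases
\[
F(t)=\int_0^tf^*\di s=\inf\{\|f_1\|_{L^1}+t\|f_2\|_{L^\infty}:f=f_1+f_2\}
\]
at most by the factor $L$. Since $\|f\|_\XX=\frac12\int_0^{+\infty}F(t)(1+t)^{-3/2}\di t$, the first claim follows.

By the Hardy--Littlewood inequality, the region $|z-x|>1$ contributes to $If(x)$ and to $P_rf(x)$ at most $\int_0^{+\infty}f^*(s)(1+s/\pi)^{-1/2}\di s\lesssim\|f\|_\XX$. The remaining parts are the convolutions of $|f|$ with $\one_{B_1}/|z|\in L^1\cap L^{3/2}$ and with a function whose integral is $2\pi\log(1+1/r)$. As $\|f\|_{L^1(B_2(x))}\lesssim\|f\|_\XX$, Young's inequality gives the bounds on $If$ and $P_rf$. The $L^2$ bound follows from $f^*(s)\lesssim(1+s)^{-1/2}\|f\|_\BB$.

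For~\eqref{eq:dual}, let $f_1=f\one_{\{|f|>f^*(1)\}}$ and $f_2=f-f_1$. Then $\|f_1\|_{L^1}+\|f_2\|_\BB\lesssim\|f\|_\XX$ and $\int h\,If=\int|f_1|\,Ih+\int h\,If_2$.
\end{proof}

Let $r=|x-y|$. If $|x-z|\le|y-z|$, then $|x-z|+r\le3|y-z|$. By symmetry,
\begin{equation}\label{eq:two}
\int\frac{|f(z)|}{|x-z|\,|y-z|}\di z\le3P_rf(x)+3P_rf(y).
\end{equation}
Using~\eqref{eq:two} and~\eqref{eq:P} if $r\le1$, and~\eqref{eq:I} if $r>1$, we obtain the usual log-Lipschitz bound
\begin{equation}\label{eq:LL}
\int_\Omega\big(|k(x,z)-k(y,z)|+|k(z,x)-k(z,y)|\big)|f(z)|\di z\lesssim\|f\|_\BB\,\ell(|x-y|).
\end{equation}

We now transfer these bounds to the sphere. Let $\Phi(x)=(x,1)/\jb x^2\in\R^3$ and
\[
\chi(x,y)=|\Phi(x)-\Phi(y)|=\frac{|x-y|}{\jb x\jb y}\le\min\{1,|x-y|\}.
\]
We have $|D\Phi(x)\xi|=|\xi|/\jb x^2$. Since $\partial_i\Phi=\Phi_3e_i-2\Phi_i\Phi$ and $|\Phi|\le1$, we also have $|D\Phi(x)-D\Phi(y)|\lesssim\chi(x,y)$.

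\begin{theorem}[Chordal estimates]\label{res:chord}
Under Assumption~\ref{ass:est}, for all $f\in\BB$ and $x,y\in\Omega$,
\begin{align}
|D\Phi(x)Kf(x)-D\Phi(y)Kf(y)|&\lesssim\|f\|_\BB\,\ell(\chi(x,y)),\label{eq:c1}\\
\int_\Omega\frac{|k(z,x)-k(z,y)|}{\jb z^2}\,|f(z)|\di z&\lesssim\|f\|_\BB\,\ell(\chi(x,y)),\label{eq:c2}\\
\int_\Omega\frac{|k(z,x)|}{\jb z^2}\,|f(z)|\di z&\lesssim\frac{\|f\|_\BB}{\jb x}.\label{eq:c3}
\end{align}
\end{theorem}

\begin{proof}
For~\eqref{eq:c1} we may assume $|x|\ge|y|$. By~\eqref{eq:LL} and~\eqref{eq:I}, the left-hand side is at most a constant times $\|f\|_\BB\big(\jb x^{-2}\ell(|x-y|)+\chi(x,y)\big)$. By concavity, $\jb x^{-2}\ell(|x-y|)\le\ell(\jb x^{-2}|x-y|)\le\ell(\chi(x,y))$.

Next, $\jb x\le\jb z+|x-z|$ gives
\[
\frac1{\jb z\,|x-z|}\le\frac1{\jb x}\Big(\frac1{|x-z|}+\frac1{\jb z}\Big).
\]
Thus the integral in~\eqref{eq:c3} is at most $C_1\jb x^{-1}(If(x)+If(0))$. Applying the same inequality to both $x$ and $y$, we see that the integral in~\eqref{eq:c2} is at most
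\[
C_2\,\chi(x,y)\Big(\int\frac{|f(z)|\di z}{|x-z|\,|y-z|}+If(x)+If(y)+If(0)\Big).
\]
We conclude by~\eqref{eq:two}, \eqref{eq:P}, \eqref{eq:I} and $\chi(x,y)\le|x-y|$.
\end{proof}

\section{Existence of Lagrangian solutions (Theorem~\ref{res:ex})}\label{sec:ex}

\begin{assumption}[Divergence and boundary condition]\label{ass:div}
There is $C_3\ge0$ such that, for all $f\in L^1\cap L^\infty$, we have $\|\div Kf\|_{L^\infty(\Omega)}\le C_3\|f\|_{L^1}$ and $Kf$ is tangent to $\partial\Omega$. If $C_3=0$, we call $k$ \emph{divergence-free}.
\end{assumption}

We use two known facts, and the regularity of $\Omega$ enters only through them.

First, by~\cite[Theorem~3.3]{CS24}, if $k$ is admissible then each $\omega_0\in L^1\cap L^\infty$ generates a global weak solution whose velocity is bounded and log-Lipschitz, locally uniformly in time, and whose vorticity is the push-forward of $\omega_0$ under the classical flow.

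Second, let $v$ be a bounded field which is tangent to $\partial\Omega$ and has an Osgood modulus of continuity. Then its classical flow has compression $\exp\int_0^t\|\div v_s\|_{L^\infty}\di s$, by mollification and Liouville's formula. Hence the solutions just described, and the Lagrangian ones in Theorem~\ref{res:CS}, satisfy Definition~\ref{def:lag} with
\begin{equation}\label{eq:L}
L=\exp(C_3T\|\omega_0\|_{L^1}).
\end{equation}

\begin{theorem}[Compactness]\label{res:comp}
Let Assumption~\ref{ass:est} hold and let $\omega^n_0\to\omega_0$ in $\XX$. Let $(\omega^n,v^n,X^n)$ be Lagrangian solutions starting from $\omega^n_0$, whose compression on each interval $[0,T]$ is independent of $n$. Then there is a Lagrangian solution $(\omega,v,X)$ starting from $\omega_0$ such that, along a subsequence, for all $T,R>0$,
\[
\sup_{t\le T}|X^n_t-X_t|\to0\ \text{ a.e.\ in }\Omega,\qquad
\sup_{t\le T}\|v^n_t-v_t\|_{L^1(\Omega_R)}\to0,
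\]
and $\omega^n_t\to\omega_t$ in the sense of distributions for every $t$.
\end{theorem}

\begin{proof}
By a diagonal argument we may fix $T$. Constants may depend on $k$, $T$, $L$ and $\sup_n\|\omega_0^n\|_\XX$. By Lemma~\ref{res:pot}, using~\eqref{eq:dual} with $h=(X^n_t)_\#\one_{\Omega_R}$, we have $\int_{\Omega_R}|v^n_t(X^n_t)|\di x\le C_R$. Therefore, for $R'>R$,
\begin{equation}\label{eq:conf}
\int_{\Omega_R}|X^n_t-X^n_s|\di x\le C_R|t-s|,\qquad
\big|\{x\in\Omega_R:\sup_{t\le T}|X^n_t(x)|\ge R'\}\big|\le\frac{C_R}{R'-R}.
\end{equation}
In the rest of the proof, $g$ denotes a bounded function with bounded support. By~\eqref{eq:trunc}, it can be taken arbitrarily close to $\omega_0$ in $\XX$.

\step1{compactness of the velocities}
Let $u^n_t=K((X^n_t)_\#g)$. By Lemma~\ref{res:pot},
\begin{equation}\label{eq:vu}
\|v^n_t-u^n_t\|_{L^1(\Omega_R)}\le C_R\|\omega^n_0-g\|_\XX.
\end{equation}
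For maps $Y,\tilde Y$ of finite compression, Fubini's theorem and~\eqref{eq:LL} with $f=\one_{\Omega_R}$ give
\begin{equation}\label{eq:YY}
\|K(Y_\#g)-K(\tilde Y_\#g)\|_{L^1(\Omega_R)}\le C_R\int_\Omega\ell(|Y-\tilde Y|)\,|g|\di y.
\end{equation}
By~\eqref{eq:conf}, \eqref{eq:YY} and Jensen's inequality, the curves $t\mapsto u^n_t\in L^1(\Omega_R)$ are equi-continuous. By~\eqref{eq:I} and~\eqref{eq:LL}, the fields $u^n_t$ are equi-bounded and equi-continuous in space. So $(u^n)$ is precompact in $C([0,T];L^1(\Omega_R))$ by the Arzel\`a--Ascoli theorem. By~\eqref{eq:vu}, the same is true of $(v^n)$. We pass to a subsequence which is Cauchy in this space for every $R$.

\step2{compactness of the flows}
We apply Lemma~\ref{res:flow}(i) to $X^n$ and $X^m$, on the set of $x\in\Omega_R$ for which both trajectories stay in $B_{R'}$. We use the splitting $\omega^n_t=(X^n_t)_\#(\omega^n_0-g)+(X^n_t)_\#g$. For each $\gamma>0$, Step~1 and~\eqref{eq:conf} yield
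\[
\limsup_{n,m\to+\infty}\big|\{x\in\Omega_R:\sup_{t\le T}|X^n_t-X^m_t|>\gamma\}\big|\le\frac{2C_R}{R'-R}+C_{R'}\|\omega_0-g\|_\XX.
\]
Letting $g\to\omega_0$ and then $R'\to+\infty$, we see that the left-hand side is zero. Thus a further subsequence converges to some map $X$, uniformly in $t$, for a.e.\ $x$.

\step3{passage to the limit}
By Fatou's lemma, $\int_\Omega\varphi(X_t)\le L\int_\Omega\varphi$ for all non-negative $\varphi\in C_c(\R^2)$, so $X_t$ has compression $L$. Set $\omega_t=(X_t)_\#\omega_0$ and $v_t=K\omega_t$. The convergence of $v^n$ to $v$ follows from~\eqref{eq:vu}, its analogue for $v$, and~\eqref{eq:YY}. Comparison with $(X^n_t)_\#g$ gives in the same way $\omega^n_t\to\omega_t$ in distributions.

By Egorov's theorem, almost all of $\Omega$ is covered by countably many bounded sets $E$ on which $X^n\to X$ uniformly and $X$ is bounded. For such a set $E$, a large $R'$ and any $w\in C_c(\R\times\R^2;\R^2)$, the compression bound gives
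\[
\limsup_{n\to+\infty}\int_0^T\!\!\int_E|v^n_t(X^n_t)-v_t(X_t)|\di x\di t\le2L\|v-w\|_{L^1((0,T)\times\Omega_{R'})}.
\]
The right-hand side can be made arbitrarily small, so Definition~\ref{def:lag}(iii) passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:ex}]
Truncate $\omega_0$ as in~\eqref{eq:trunc} and take the solutions given by~\cite[Theorem~3.3]{CS24}. If $\omega_0\in L^1$ or $C_3=0$, their compression~\eqref{eq:L} is bounded uniformly in $n$. Hence Theorem~\ref{res:comp} applies.
\end{proof}

\begin{remark}[Stability]\label{rem:stab}
If $\omega_0\in\UU$, the limit in Theorem~\ref{res:comp} is unique by Theorem~\ref{res:uniq}. Then the whole sequence converges, with the flows converging locally in measure. Note also that the $L^1\cap L^p_{\ul}$ solutions of Theorem~\ref{res:CS} are constructed in~\cite{CS24} as limits of solutions with truncated data. By Theorem~\ref{res:comp}, they are Lagrangian for every $p>2$.
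\end{remark}

\section{Uniqueness of solutions (Theorem~\ref{res:uniq})}\label{sec:un}

We first put the $\log\log$ condition in discrete form.

\begin{lemma}\label{res:disc}
Let $\sigma\in\{m_f,\tau_f\}$ and $\lambda_j=\min\{\lambda\ge1:\sigma(\lambda)\le r_j\}$. Then $\sigma$ satisfies the $\log\log$ condition if and only if $\sum_j1/\lambda_j=+\infty$.
\end{lemma}

\begin{proof}
We have $\sum_j1/\lambda_j=\int_1^{+\infty}\#\{j\ge1:\sigma(\lambda)\le r_j\}\,\lambda^{-2}\di\lambda$. Once $\sigma(\lambda)\le1/4$, the cardinality equals $\lfloor\log_2\log_2(1/\sigma(\lambda))\rfloor$.
\end{proof}

The velocity may be unbounded, so distant particles could approach the origin quickly. The weight in $\tau_f$ is chosen to control this effect.

\begin{lemma}[Propagation of the localized tail]\label{res:tail}
Let Assumption~\ref{ass:est} hold and let $(\omega,v,X)$ be a Lagrangian solution starting from $\omega_0\in\XX$. For $t\le T$ and $\lambda\ge1$,
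\[
\int_{\{|\omega_0|>\lambda\}}\frac{|\omega_0(x)|}{\jb{X_t(x)}}\di x\lesssim\tau_{\omega_0}(\lambda)^{1/3},
\]
with a constant independent of $t$ and $\lambda$.
\end{lemma}

\begin{proof}
Write $\tau=\tau_{\omega_0}(\lambda)$, which we may assume positive, and $m=m_{\omega_0}(1)\ge\tau$. For $\eta\in(0,\frac12]$ let
\[
E=\{x:\lambda<|\omega_0(x)|\le\eta^2|x|^2\},\qquad
E_t=\{x\in E:|X_s(x)-x|<|x|/2\text{ for all }s\le t\}.
\]
On $\{|\omega_0|>\lambda\}\setminus E$ we have $|\omega_0|+|x|^2\le2\eta^{-2}|\omega_0|$, so this set contributes at most $2\eta^{-2}\tau$ to the integral. On $E$ we have $|x|\ge1/\eta$, so $E_T$ contributes at most $2\eta m$.

It remains to bound the mass of $E\setminus E_T$. Let $\varrho_t=(X_t)_\#(|\omega_0|\one_{E_t})$ and $h_t(y)=\varrho_t(y)/|y|$. Since $|x|/2\le|X_t(x)|\le3|x|/2$ on $E_t$,
\[
\varrho_t=0\ \text{ on }B_{1/(2\eta)},\qquad\|\varrho_t\|_{L^1}\le m,\qquad\varrho_t(y)\le4L\eta^2|y|^2.
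\]
In particular $\|h_t\|_{L^1}\le2\eta m$. We claim that also $\|Ih_t\|_{L^\infty}\lesssim\eta$. Fix $z\in\R^2$. The points $y$ with $4\eta|y||y-z|\ge1$ contribute at most $4\eta m$ to $Ih_t(z)$. Any other $y\notin B_{1/(2\eta)}$ satisfies $|y-z|\le\frac12\le\frac12|y|$, hence $\frac23|z|\le|y|\le2|z|$. For such $y$ we thus have $h_t(y)\le8L\eta^2|z|$ and $|y-z|\le1/(\eta|z|)$. These points contribute at most $16\pi L\eta$, which proves the claim.

If $x\in E\setminus E_T$, then $|x|/2\le\int_0^T|v_t(X_t(x))|\one_{E_t}(x)\di t$. By~\eqref{eq:dual} we get
\[
\int_{E\setminus E_T}|\omega_0|\di x\le3\int_0^T\!\!\int_\Omega|v_t|\,h_t\di y\di t\lesssim\eta.
\]
The whole integral is therefore $\lesssim\eta^{-2}\tau+\eta$, and we choose $\eta=\min\{\frac12,\tau^{1/3}\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:uniq}]
Let $(\omega,v,X)$ and $(\tilde\omega,\tilde v,\tilde X)$ be Lagrangian solutions starting from $\omega_0\in\UU$, and fix $T>0$. Implicit constants may depend on $k$, $T$, $\omega_0$ and the compression of the two flows. In Steps~1--3, including Lemma~\ref{res:tail}, only the restrictions of the flows to $S=\{\omega_0\ne0\}$ are used.

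\step1{the distance between the flows}
Let $\bar\omega=\min\{|\omega_0|,1\}\in\BB\subset L^2\cap L^\infty$ and
\[
\delta_t(x)=\chi(X_t(x),\tilde X_t(x)),\qquad D(t)=\int_S\delta_t\,\bar\omega\di x.
\]
For a.e.\ $x$ the function $t\mapsto\delta_t(x)$ is absolutely continuous, with $\delta_0=0$ and
\begin{equation}\label{eq:ddelta}
|\partial_t\delta_t|\le|D\Phi(X_t)v_t(X_t)-D\Phi(\tilde X_t)\tilde v_t(\tilde X_t)|.
\end{equation}
By~\eqref{eq:I}, the fields $\jb\cdot^{-2}v_t$ and $\jb\cdot^{-2}\tilde v_t$ are bounded in $L^{3/2}(\Omega)$. By the compression bound, the right-hand side of~\eqref{eq:ddelta} is bounded in $L^{3/2}(S)$ for $t\le T$, and hence so is $\delta_t$. Since $\bar\omega\in L^3\cap L^2$, the function $D$ is Lipschitz, $D(0)=0$, and $\int_S\delta_t^{3/4}\bar\omega\di x\lesssim1$.

For $r\in[0,1]$ and $\eps\in(0,1)$, distinguishing the cases $r\ge\eps$ and $r<\eps$ gives
\[
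\ell(r)\le r(1-\log\eps)+C\eps^{1/8}r^{3/4}.
\]
Choosing $\eps=D(t)^8$, we obtain
\begin{equation}\label{eq:jensen}
\int_S\ell(\delta_t)\,\bar\omega\di x\lesssim D(t)\log\frac1{D(t)}\qquad\text{if }0<D(t)\le\tfrac12.
\end{equation}

\step2{cutting the datum}
Fix $t$ and drop it from the notation. Given $\lambda\ge1$, write $\omega_0=g+h$ with $g=\omega_0\one_{\{|\omega_0|\le\lambda\}}$, so that $|g|\le\lambda\bar\omega$. Let $u=K(X_\#g)$ and $w=K(X_\#h)$, and define $\tilde u,\tilde w$ in the same way from $\tilde X$. The right-hand side of~\eqref{eq:ddelta} is at most
\[
|D\Phi(X)u(X)-D\Phi(\tilde X)u(\tilde X)|
+\frac{|u-\tilde u|(\tilde X)}{\jb{\tilde X}^2}
+\frac{|w|(X)}{\jb X^2}+\frac{|\tilde w|(\tilde X)}{\jb{\tilde X}^2}.
\]
Since $\|X_\#g\|_\BB\lesssim\lambda$, the first term is $\lesssim\lambda\,\ell(\delta)$ by~\eqref{eq:c1}. For the second term, \eqref{eq:c2} with $f=\tilde X_\#\bar\omega$ gives
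\[
\int_S\frac{|u-\tilde u|(\tilde X)}{\jb{\tilde X}^2}\,\bar\omega\di x
\le\int_S|g(y)|\int_\Omega\frac{|k(z,X(y))-k(z,\tilde X(y))|}{\jb z^2}f(z)\di z\di y
\lesssim\lambda\int_S\ell(\delta)\,\bar\omega\di y.
\]
For the third term, \eqref{eq:c3} with $f=X_\#\bar\omega$ and Lemma~\ref{res:tail} give
\[
\int_S\frac{|w|(X)}{\jb X^2}\,\bar\omega\di x
\le\int_S|h(y)|\int_\Omega\frac{|k(z,X(y))|}{\jb z^2}f(z)\di z\di y
\lesssim\int_S\frac{|h|}{\jb X}\di y\lesssim\tau_{\omega_0}(\lambda)^{1/3}.
\]
The fourth term is treated like the third. In view of~\eqref{eq:jensen}, for a.e.\ $t\le T$ with $0<D(t)\le\frac12$ we have
\begin{equation}\label{eq:main}
|D'(t)|\lesssim\lambda\,D(t)\log\frac1{D(t)}+\tau_{\omega_0}(\lambda)^{1/3}\qquad\text{for all }\lambda\ge1.
\end{equation}

\step3{choice of the height}
Suppose that $D\not\equiv0$ on $[0,T]$. Then, for all large $j$, the function $D$ crosses the interval $(r_{j+1},r_j)$. The sets $J_j=\{t\le T:r_{j+1}<D(t)<r_j\}$ are pairwise disjoint. Let $\lambda_j$ be as in Lemma~\ref{res:disc} for $\sigma=\tau_{\omega_0}$. On $J_j$ we use~\eqref{eq:main} with $\lambda=\lambda_{j+3}$, for which $\tau_{\omega_0}(\lambda)^{1/3}\le r_{j+1}^{4/3}\le D(t)$. This yields
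\[
2^j\log2=\log\frac{r_j}{r_{j+1}}\le\int_{J_j}\frac{|D'|}D\di t\lesssim2^j\lambda_{j+3}\,|J_j|.
\]
Since $\sum_j|J_j|\le T$, the series $\sum_j1/\lambda_j$ converges, contradicting $\omega_0\in\UU$. Hence $X=\tilde X$ a.e.\ on $S$, so that $\omega=\tilde\omega$ and $v=\tilde v$.

\step4{the flows outside $S$}
Since $v=\tilde v$, Lemma~\ref{res:flow}(ii) gives $X=\tilde X$ a.e.\ on each $\Omega_R$. This proves the first assertion.

\step5{renormalized solutions}
We use Ambrosio's superposition principle~\cite[Theorem~3.4]{AC14}: if $0\le\varrho\in L^\infty((0,T);L^1(\R^2))$ solves $\partial_t\varrho+\div(v\varrho)=0$ with datum $\varrho_0$, and $v\varrho\in L^1((0,T)\times\R^2)$, then there are probability measures $\pi_x$, concentrated on integral curves of $v$ starting at $x$, such that $\int\pi_x\,\varrho_0(x)\di x$ has marginal $\varrho_t\Leb$ at a.e.\ time $t$.

Let $\omega$ be a renormalized solution and $v=K\omega$. Fix a countable family of non-negative functions $\beta$ as in the definition, containing sequences that increase to $\one_{\{s\ne0\}}$, to $s^+$ and to $s^-$. Each $\beta(\omega_t)$ is bounded in $L^1\cap L^\infty$. By~\eqref{eq:dual} the principle applies to it, and gives measures $\pi^\beta_x$. For $\beta,\tilde\beta$ in the family, possibly equal, consider the measure on pairs of curves
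\[
\nu=\int\pi^\beta_x\otimes\pi^{\tilde\beta}_x\,\min\{\beta(\omega_0(x)),\tilde\beta(\omega_0(x))\}\di x.
\]
By Lemma~\ref{res:flow}(ii), $\nu$ is concentrated on the diagonal. So for a.e.\ $x\in S$ there is one integral curve $t\mapsto X_t(x)$ which carries $\pi^\beta_x$ for every $\beta$ with $\beta(\omega_0(x))>0$. Thus $\beta(\omega_t)=(X_t)_\#\beta(\omega_0)$ for a.e.\ $t$.

By monotone convergence, $\omega_t=(X_t)_\#\omega_0$ and $(X_t)_\#\Leb_S\le\Leb_\Omega$ for a.e.\ $t$. The last inequality extends to all $t$ by Fatou's lemma. Steps~1--3 now apply to $X$ and to the Lagrangian solution given by Theorem~\ref{res:ex}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{res:cor}]
Let $\lambda_j$ be as in Lemma~\ref{res:disc} for $\sigma=\tau_f$.

(i) Let $\|f\|_{L^p_{\ul}}\le A\Theta(p)$ with $A\Theta(1)\ge1$. Put $\lambda=eA\Theta(p)$ and $E=\{|f|>\lambda\}$. By Chebyshev's inequality, $|E\cap B_1(x)|\le e^{-p}$ for all $x\in\Omega$. Using the Cauchy--Schwarz inequality first globally and then on unit balls, we get
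\[
\tau_f(\lambda)^2\le m_f(1)\int_E\frac{|f|^3}{\jb x^4}\di x\lesssim m_f(1)\,\|f\|_{L^6_{\ul}}^3\,e^{-p/2}.
\]
Thus $\lambda_j\le eA\Theta(2^{j+2})$ for large $j$, and~\eqref{eq:yud} says that $\sum_j1/\Theta(2^j)=+\infty$.

(ii) If $|f(x)|>M(R)$, then $|x|>R$. Hence $\tau_f(M(R))\lesssim m_f(1)/R$ for $R\ge1$, and $\lambda_j\le M(1/r_{j+1})$ for large $j$. Condition~\eqref{eq:growth} is equivalent to $\sum_j1/M(1/r_j)=+\infty$.

(iii) For large $\lambda$, the integral in~\eqref{eq:loglog} over $(\lambda,+\infty)$ is at least $\lambda^{-1}\log\log(1/\sigma(\lambda))$. Therefore
\begin{equation}\label{eq:limsup}
\limsup_{\lambda\to+\infty}\frac1\lambda\log\log\frac1{m_f(\lambda)}>0\quad\Longrightarrow\quad f\in\UU.
\end{equation}
Let $U_n$ be the set of $f\in L^1\cap L^p$ such that $\|(|f|-\lambda)^+\|_{L^1}<\exp(-e^\lambda)$ for some $\lambda\ge n$. This set is open, and it is dense because it contains the bounded functions. Since $m_f(2\lambda)\le2\|(|f|-\lambda)^+\|_{L^1}$, we have $\bigcap_nU_n\subset\UU$ by~\eqref{eq:limsup}.

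(iv) Choose $a_j\uparrow+\infty$ with $m_f(a_{j+1})\le\exp(-e^{a_j})$, and let $E$ be the union of the sets $\{a_j<|f|\le a_{j+1}\}$ with $j$ even. The tail of $f\one_E$ at $a_j$ is at most $m_f(a_{j+1})$ for odd $j$. The same holds for $f\one_{\Omega\setminus E}$ and even $j$. So~\eqref{eq:limsup} applies to both functions.
\end{proof}

\begin{remark}[The torus]\label{rem:torus}
Theorems~\ref{res:uniq} and~\ref{res:ex} also hold on $\R^2/\mathbb Z^2$, with $\XX=L^1$ and $\tau_f=m_f$. In the proofs one reads both $|x-y|$ and $\chi(x,y)$ as the geodesic distance, $\jb x$ as $1$, and $D\Phi$ as the identity. Theorem~\ref{res:chord} then reduces to~\eqref{eq:I} and~\eqref{eq:LL}, and Lemma~\ref{res:tail} is trivial.
\end{remark}

\section{Optimality of the criterion (Theorem~\ref{res:opt})}\label{sec:opt}

In this section $\Omega=\R^2$, which we identify with $\mathbb C$. We start with the system of ODEs behind the construction.

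\begin{lemma}\label{res:ode}
Let $\alpha_n,\beta_n\ge0$ for $n\ge2$. Assume that $1\lesssim\alpha_n,\beta_n\lesssim n^2$ for large $n$, and that $1/\alpha_n$ is summable over those $n$. Then the system
\begin{equation}\label{eq:ode}
s_n'=2^n\alpha_n\sin(3s_n)+r_n^{40}\beta_{n+1}\sin s_{n+1},\qquad s_n(0)=0\qquad(n\ge2)
\end{equation}
has a smooth solution on $[0,+\infty)$ in which $s_n$ takes the value $\pi/6$ for all large $n$.
\end{lemma}

\begin{proof}
Write $p_n=2^n\alpha_n$ and $q_n=r_n^{40}\beta_{n+1}$, and fix $n_1$ such that the assumed bounds and $0<q_n<p_n$ hold for $n\ge n_1$. Given $N>n_1$, set $s_N\equiv\pi/6$ and solve~\eqref{eq:ode} successively for $n=N-1,\dots,n_1$.

If $s_{n+1}\in[0,\pi/2]$, the right-hand side of~\eqref{eq:ode} is non-negative for $s_n\in[0,\pi/6]$ and negative for $s_n=\pi/2$. By induction, each $s_n$ stays in $[0,\pi/2]$, and it stays in $[\pi/6,\pi/2]$ once it has reached $\pi/6$.

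After $s_{n+1}$ has reached $\pi/6$, and as long as $s_n\le\pi/6$, we have $s_n'\ge p_ns_n+q_n/2$. So $s_n$ reaches $\pi/6$ after a further time of at most
\[
p_n^{-1}\log(1+2p_n/q_n)\le C/\alpha_n.
\]
Therefore $s_n(t)\ge\pi/6$ for $t\ge C\sum_{j\ge n}1/\alpha_j$, with $C$ independent of $N$. As $|s_n'|\le p_n+q_n$, we can let $N\to+\infty$ by the Arzel\`a--Ascoli theorem and a diagonal argument. We then solve the finitely many equations with $n<n_1$ one after another. Smoothness follows by differentiating~\eqref{eq:ode}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:opt}]
The proof has four steps.

\step1{the kernel}
We use two families of closed squares $(Q_n)_{n\ge2}$, where $Q_n$ has side $r_n$. In the \emph{near} family the center of $Q_n$ is $(4r_n,0)$, and in the \emph{far} family it is $(2/r_n,0)$. All these squares are disjoint and lie in $\{x_1>0\}$. We carry out the following construction for each family.

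Divide $Q_n$ into square \emph{cells} of side $\rho_n=r_n^6$. Let $Z_n$ be the set of their centers, and fix a point $z_n\in Z_n$. For $z\in Z_n$, the square $Q_n$ contains a quarter of the disc $B_{r_n/2}(z)$, so
\[
\Sigma_z=\sum_{z'\in Z_n}\frac{\rho_n^2}{|z-z'|^2+r_n^4}\gtrsim\int_{Q_n}\frac{\di y}{|z-y|^2+r_n^4}\gtrsim\log\frac1{r_n}\gtrsim2^n.
\]
We define
\[
c_{zz'}=\frac{2^n}{\Sigma_z}\,\frac{\rho_n^2}{|z-z'|^2+r_n^4},\qquad\text{so that}\quad\sum_{z'\in Z_n}c_{zz'}=2^n.
\]
Let $\zeta\in C^\infty_c(B_{1/2})$ be radial, with $\zeta=1$ on $B_{1/4}$. Set $b(x)=\zeta(x)x^\perp$ and $\varphi_j(y)=\zeta(y)|y|^2\operatorname{Im}(y^j)$ for $j=1,3$. For $z\in Z_n$, let
\[
b_z(x)=\rho_n\,b\Big(\frac{x-z}{\rho_n}\Big),\qquad\varphi_{j,z}(y)=\rho_n^{-2}\varphi_j\Big(\frac{y-z}{\rho_n}\Big).
\]
The kernel $k_*$ is the sum, over the two families, of
\[
\sum_{n\ge2}\sum_{z\in Z_n}b_z(x)\Big(\sum_{z'\in Z_n}c_{zz'}\,\varphi_{3,z'}(y)+r_n^{40}\,\varphi_{1,z_{n+1}}(y)\Big).
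\]

The individual products in this sum have disjoint supports in $\R^4$. On the support of $c_{zz'}b_z(x)\varphi_{3,z'}(y)$ we have $|x-y|\le|z-z'|+\rho_n\lesssim r_n$. This product has size $\lesssim r_n^2$ and gradient $\lesssim(|x-y|^2+r_n^4)^{-1}$. On the support of $r_n^{40}b_z(x)\varphi_{1,z_{n+1}}(y)$ we have $|x-y|\lesssim r_n^{-2}$. This product and its gradient are $\lesssim r_n^{40}\rho_n\rho_{n+1}^{-3}=r_n^{10}$. Hence $k_*$ is bounded, continuous, smooth away from $(0,0)$ and divergence-free in $x$, and
\[
|k_*(x,y)|\lesssim|x-y|^{-1},\qquad|\nabla k_*(x,y)|\lesssim|x-y|^{-2}.
\]
These two bounds imply the oscillation bound in~\eqref{eq:ker}: use the mean value theorem if $|x-y|\le\frac12\max\{|x-z|,|y-z|\}$, and the size bound otherwise. So $k_*$ is admissible, and so is $k_{\rm BS}+\eps k_*$.

\step2{exact solutions}
Fix one of the two families and an index $n_0\ge2$. For $n\ge n_0$, let $\kappa_n\in\{-1,1\}$ and let $h_n\in L^1$ be radial and supported in $\overline B_{1/8}$. Assume that
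\begin{equation}\label{eq:h}
\int h_n\ge0,\quad\int|y|^2h_n\ge0,\quad\int(1+|y|^2)h_n\eqsim A_n,\quad1\le A_n\le n^2,\quad\sum_n\frac1{A_n}<+\infty.
\end{equation}
Given angles $(s_n)$, define $\omega$ on the cell with center $z\in Z_n$, for $n\ge n_0$, by
\[
\omega(z+\rho_ny)=\kappa_n\,h_n\big(y-\tfrac18\kappa_ne^{is_n}\big).
\]
Let $\omega=0$ on all other squares of the two families. Outside the squares, let $\omega$ be any fixed function in $\XX$.

The polynomial $H(y)=|y|^2\operatorname{Im}(y^j)$ is biharmonic, with $\Delta H=4(j+1)\operatorname{Im}(y^j)$. Its mean over $\partial B_r(w)$ is therefore $H(w)+\frac{r^2}4\Delta H(w)$. Since $j$ is odd, we obtain for $z\in Z_n$
\begin{equation}\label{eq:mom}
\int\varphi_{j,z}\,\omega\di y=\gamma_{j,n}\sin(js_n),\qquad
\gamma_{j,n}=8^{-j}\int\Big(\frac1{64}+(j+1)|y|^2\Big)h_n\di y\eqsim A_n.
\end{equation}
Put $\gamma_{j,n}=0$ for $n<n_0$, and let $\alpha_n=\eps\gamma_{3,n}$ and $\beta_n=\eps\gamma_{1,n}$.

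Let $(s_n(t))$ solve~\eqref{eq:ode}, and let $\omega_t$ be the corresponding vorticity. By~\eqref{eq:mom}, the velocity generated by $\omega_t$ through the kernel $\eps k_*$ is $\sum_n\sum_{z\in Z_n}s_n'(t)\,b_z$. On the cell with center $z\in Z_n$, the flow of this field is
\[
X_t(x)=z+\exp\Big(is_n(t)\,\zeta\Big(\frac{x-z}{\rho_n}\Big)\Big)(x-z),
\]
and elsewhere it is the identity. It preserves area and rotates the disc $B_{\rho_n/4}(z)$ rigidly, so $\omega_t=(X_t)_\#\omega_0$. Thus every solution of~\eqref{eq:ode} gives a Lagrangian solution for the kernel $\eps k_*$. By~\eqref{eq:mom}, the zero solution and the solution of Lemma~\ref{res:ode} give different vorticities with the same initial datum.

Now suppose in addition that each $h_n$ is smooth with $\int h_n=0$, and that $\omega=0$ outside the squares. The Biot--Savart field of each vortex is then circular and vanishes outside the disc of radius $\rho_n/8$ carrying the vortex. The flow $W_t$ of $K_{\rm BS}\omega_0$ therefore preserves area and preserves $\omega_0$. Since $X_t$ moves each of these discs rigidly and the Biot--Savart law commutes with rigid motions, $X_t\circ W_t$ is a flow of $(K_{\rm BS}+\eps K_*)\omega_t$. It pushes $\omega_0$ forward to $\omega_t$. So the same two vorticities are Lagrangian solutions for the kernel $k_{\rm BS}+\eps k_*$.

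\step3{proof of (i)}
If $\omega_0$ is a rearrangement of $f$, then $\tau_{\omega_0}\le m_{\omega_0}=m_f$. So (a) implies (b) by Theorem~\ref{res:uniq}, and (b) clearly implies (c).

Assume that (a) fails. Let $\lambda_n$ be as in Lemma~\ref{res:disc} for $\sigma=m_f$, and set $A_n=\min\{\lambda_n/2,n^2\}$. Then $\sum_n1/A_n<+\infty$. For $n\ge n_0$, with $n_0$ large, we have $1\le A_n<\lambda_n$ and hence
\begin{equation}\label{eq:mass}
m_f(A_n)>r_n.
\end{equation}
Let $\nu$ be the restriction of $f_\#\Leb$ to $\R\setminus\{0\}$. By~\eqref{eq:mass} there is a sign $\kappa_n$ such that $\int_{\{\kappa_ns>A_n\}}|s|\di\nu\ge r_n/2$. Let $\nu_n=\vartheta_n\one_{\{\kappa_ns>A_n\}}\nu$, where $\vartheta_n>0$ is fixed by $\int|s|\di\nu_n=A_nr_n^2/64$. Then
\[
\nu_n(\R)\le\frac{r_n^2}{64},\qquad\sum_n\vartheta_n\le\sum_{n\ge2}n^2r_n<1.
\]
Let $h_n\ge0$ be the radially non-increasing function such that $\kappa_nh_n$ has distribution $r_n^{-2}\nu_n$ on $\R\setminus\{0\}$. It is supported in $\overline B_{1/8}$ and $\int h_n=A_n/64$, so~\eqref{eq:h} holds.

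We use Step~2 with the near family and $\eps=1$. Since $Q_n$ has $(r_n/\rho_n)^2$ cells, the restriction of $\omega_0$ to $Q_n$ has distribution $\nu_n$. The measure $\nu-\sum_n\nu_n$ is non-negative and finite away from $0$. It is therefore the distribution of a function supported in $\{x_1\le0\}$, which we take as $\omega_0$ outside the squares. Then $\omega_0$ is a rearrangement of $f$ with two Lagrangian solutions, so (c) fails.

\step4{proof of (ii) and (iii)}
Fix a radial $h\in C^\infty_c(B_{1/8})$ with $|h|\le1$, $\int h=0$ and $\int|y|^2h>0$. We use the last part of Step~2, with $h_n=A_nh$ and $\kappa_n=1$.

For (ii), take the near family, with $A_n$ and $n_0$ as in Step~3. Given $\lambda>0$, let $j\ge n_0$ be the first index with $A_j>\lambda$. By~\eqref{eq:mass},
\[
m_{\omega_0}(\lambda)\le\sum_{n\ge j}n^2r_n^2\le r_j<m_f(A_j)\le m_f(\lambda).
\]

For (iii), take the far family and $A_n=\min\{M(1/r_n),n^2\}$. Since~\eqref{eq:growth} fails, $\sum_n1/A_n<+\infty$. As $|x|\ge1/r_n$ on $Q_n$, we have $|\omega_0(x)|\le M(|x|)$. Moreover $\|\omega_0\|_{L^p}^p\le\sum_nn^{2p}r_n^2<+\infty$. Each bounded set meets finitely many of these squares, so both solutions are smooth in $(t,x)$.
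\end{proof}

\begin{remark}[Regularity in the second variable]\label{rem:second}
If the oscillation bound is imposed only in the first variable, uniqueness fails even for bounded data. Let $E\subset B_{1/4}$ be the union of the sectors $\frac1{2n+1}<\arg y<\frac1{2n}$, $n\ge1$, and let $k(x,y)=b(x)\one_{B_{1/4}\setminus E}(y)$. Then $\omega_t=\one_{e^{is(t)}E}$ is a solution whenever $s'=|e^{is}E\setminus E|$. The right-hand side is continuous, vanishes at $s=0$, and is $\gtrsim\sqrt s$ for small $s>0$. So this equation has more than one solution with $s(0)=0$.
\end{remark}

\appendix

\section{A stability lemma for flows}\label{sec:app}

For the Biot--Savart kernel on $\R^2$ and $L^1$ vorticities, estimates of the following kind are due to Bouchut and Crippa~\cite{BC13}. The proof below uses no cancellation in the kernel.

\begin{lemma}\label{res:flow}
Let Assumption~\ref{ass:est} hold and let $(G,\nu)$ be a finite measure space. Let $Y,\tilde Y\colon[0,T]\times G\to\R^2$ be measurable families of integral curves of Borel fields $v,\tilde v$. Assume that $Y_0=\tilde Y_0$ and that $(Y_t)_\#\nu\le L\Leb_\Omega$ and $(\tilde Y_t)_\#\nu\le L\Leb_\Omega$ for a.e.\ $t$.
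\begin{enumerate}[(i)]
\item Suppose that all curves lie in $B_R$ and that $v_t=K(f_t+g_t)$, with $\int_0^T\|g_t\|_\BB\di t\le A$. Then, for each $\gamma>0$,
\[
\nu\Big(\Big\{\sup_{t\le T}|Y_t-\tilde Y_t|>\gamma\Big\}\Big)\le C\int_0^T\|f_t\|_\XX\di t+C'\|v-\tilde v\|_{L^1((0,T)\times\Omega_R)},
\]
where $C$ depends only on $k,L,R$, and $C'$ only on $k,L,A,\gamma$.
\item If $v=\tilde v=K\omega$ with $\omega\in L^\infty((0,T);\XX)$, then $Y=\tilde Y$ $\nu$-a.e.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $E\subset G$ be the set to be estimated, and let $d(t)=|Y_t-\tilde Y_t|$. Fix $j_0$ with $r_{j_0}\le\gamma$, and let $N\ge1$ be an integer to be chosen. At each point of $E$, the function $d$ crosses $(r_{j+1},r_j)$ for all $j_0\le j<j_0+N$. Thus
\[
2^j\log2\le\int_{J_j}\frac{|d'|}d\di t,\qquad J_j=\{t:r_{j+1}<d(t)<r_j\}.
\]
Since $P_r$ decreases with $r$, the bounds~\eqref{eq:ker}, \eqref{eq:two} and~\eqref{eq:P} give, a.e.\ on $J_j$,
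\[
\frac{|d'|}d\lesssim2^j\|g_t\|_\BB+P_{r_{j+1}}f_t(Y_t)+P_{r_{j+1}}f_t(\tilde Y_t)+\frac{|v_t-\tilde v_t|(\tilde Y_t)}{r_{j_0+N}}.
\]
We integrate over $J_j$, divide by $2^j$ and sum over $j$. The sets $J_j$ are disjoint, so $\nu$-a.e.\ on $E$ we find, with $C_0$ depending only on $k$,
\[
\frac N{C_0}\le A+\sum_{j=j_0}^{j_0+N-1}2^{-j}\int_0^T\big(P_{r_{j+1}}f_t(Y_t)+P_{r_{j+1}}f_t(\tilde Y_t)\big)\di t+\int_0^T\frac{|v_t-\tilde v_t|(\tilde Y_t)}{r_{j_0+N}}\di t.
\]
Choose $N\ge2C_0A$, so that $A$ is absorbed by the left-hand side, and integrate over $E$. By the compression bound and~\eqref{eq:P}, each of the $N$ terms of the sum contributes at most $C_RL\int_0^T\|f_t\|_\XX\di t$. The last term contributes at most $Lr_{j_0+N}^{-1}\|v-\tilde v\|_{L^1((0,T)\times\Omega_R)}$. Dividing by $N$ gives the claim.

(ii) Restrict $\nu$ to the set where both curves lie in $B_R$. Apply (i) with $g=\omega\one_{\{|\omega|\le n\}}\one_{B_n}$ and $f=\omega-g$. By~\eqref{eq:trunc} and dominated convergence, the right-hand side tends to zero as $n\to+\infty$. Since $R$ and $\gamma$ are arbitrary, the conclusion follows.
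\end{proof}

\begin{thebibliography}{99}

\bibitem{AC14} L.~Ambrosio and G.~Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{144} (2014).

\bibitem{BK14} F.~Bernicot and S.~Keraani, \emph{On the global well-posedness of the 2D Euler equations for a large class of Yudovich type data}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem{BBC16} A.~Bohun, F.~Bouchut and G.~Crippa, \emph{Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy}, Nonlinear Anal. \textbf{132} (2016).

\bibitem{BC13} F.~Bouchut and G.~Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. \textbf{10} (2013).

\bibitem{Ch26} H.~Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

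\bibitem{Co26} M.~P.~Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CD08} G.~Crippa and C.~De~Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616} (2008).

\bibitem{CS24} G.~Crippa and G.~Stefani, \emph{An elementary proof of existence and uniqueness for the Euler flow in localized Yudovich spaces}, Calc. Var. Partial Differential Equations \textbf{63} (2024), Article 168; arXiv:2110.15648.

\bibitem{DL89} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989).

\bibitem{DM23} \'O.~Dom\'inguez and M.~Milman, \emph{Uniqueness for 2D Euler and transport equations via extrapolation}, preprint (2023).

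\bibitem{G26} L.~Galeati, \emph{The 2D Euler equations are well-posed for generic initial data in $L^2$}, arXiv:2604.14100.

\bibitem{HQSZa} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HQSZb} T.~Y.~Hou, X.~Qin, P.~Song and W.~Zhang, \emph{A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

\bibitem{IKKL26} H.~In, D.~Kim, J.~Kim and S.~Lee, \emph{A Lagrangian approach to uniqueness for active scalars in generalized mean oscillation spaces}, arXiv:2611.07834.

\bibitem{J10} P.-E.~Jabin, \emph{Differential equations with singular fields}, J. Math. Pures Appl. \textbf{94} (2010).

\bibitem{LL15} H.~Li and D.~Luo, \emph{A unified treatment for ODEs under Osgood and Sobolev type conditions}, Bull. Sci. Math. \textbf{139} (2015).

\bibitem{MP94} C.~Marchioro and M.~Pulvirenti, \emph{Mathematical theory of incompressible nonviscous fluids}, Springer, 1994.

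\bibitem{T04} Y.~Taniuchi, \emph{Uniformly local $L^p$ estimate for 2-D vorticity equation and its application to Euler equations with initial vorticity in bmo}, Comm. Math. Phys. \textbf{248} (2004).

\bibitem{V99} M.~Vishik, \emph{Incompressible flows of an ideal fluid with vorticity in borderline spaces of Besov type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{32} (1999).

\bibitem{Y63} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. \textbf{3} (1963).

\bibitem{Y95} V.~I.~Yudovich, \emph{Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. \textbf{2} (1995).

\end{thebibliography}

\end{document}
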